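\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\half}{\tfrac12}
\newcommand{\sums}{\sideset{}{^*}\sum}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{\scshape A positive proportion of nonvanishing\\ for $\mathrm{GL}(4)\times\mathrm{GL}(2)$ $L$-functions}
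\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every unitary cuspidal automorphic representation $\Pi$ of $\GL(4)$ over $\Q$ and every $k\ge2$, the central value $L(\frac12,\Pi\times f)$ is nonzero for a positive proportion of the holomorphic newforms $f$ of weight $k$ and arbitrary nebentypus, ordered by level. The result is unconditional. It rests on a large sieve inequality for $\Gamma_1(q)$ which, for coefficients coming from $\GL(4)$, holds beyond the length of the approximate functional equation.
\end{abstract}

\section{Introduction}

Much of what is known about moments of $L$-functions in higher rank depends on the Voronoi formula for $\GL(N)$ of Miller and Schmid \cite{MS}. Li and Miller found a ``balanced'' variant on $\GL(4)$ that carries Kloosterman sums on both sides, and it was extended to $\GL(N)$ by Zhou \cite{Zh} and by Miller and Zhou \cite{MZ}.

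The principal application of the balanced formula is to nonvanishing. Blomer, Li, and Miller \cite{BLM} used it to prove that if a cuspidal representation $\Pi$ of $\GL(4)$ is self-dual and unramified at all finite places, then $L(\frac12,\Pi\times\pi)\neq0$ for infinitely many Maass forms $\pi$ of level one. Among the roughly $T^2$ forms with spectral parameter at most $T$, their argument produces any fixed multiple of $\log\log T$. For twists by Dirichlet characters, Radziwi\l\l\ and Yang \cite{RY}, building on work of Luo \cite{Luo}, obtained $\gg Q^2/(\log Q)^4$ nonzero central values among the characters of conductor at most $Q$.

One expects a positive proportion in all such problems. This is known when the fixed form is on $\GL(2)$; see \cite{KMV} for the level aspect and \cite{WW} for the weight aspect. The proofs require a mollified second moment. In degree four the closest result in the level aspect is the bound of Chandee and Li \cite{CL} for the eighth moment of $L(\frac12,f)$ over $\Gamma_1(q)$, which uses the asymptotic large sieve of Iwaniec and Li \cite{IL} and loses a factor $q^\varepsilon$. To our knowledge, a positive proportion has not been obtained for any family of $\GL(1)$- or $\GL(2)$-twists of a general cusp form on $\GL(4)$. In this paper we obtain one for $\GL(2)$-twists.

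Our proof differs from that of \cite{BLM} in using no spectral reciprocity formula. The off-diagonal terms of the second moment turn out to be governed by sums of the kind that occur in the balanced formula, at the length where that formula is self-dual and gives no saving. We therefore estimate these sums directly, as Fourier coefficients of a bounded cusp form along the unipotent radical of a Shalika subgroup (Lemma~\ref{lem:key}). This step is a quantitative version of the exchange of roots of \cite{JS} and \cite{GRS}.

Some notation is needed to state the results. Write $e(x)=\exp(2\pi ix)$ and fix an integer $k\geq2$. A \emph{newform} is a normalized holomorphic newform
$f(z)=\sum_{n\ge1}\lambda_f(n)n^{(k-1)/2}e(nz)$
of weight $k$, of any level $q$ and any nebentypus $\chi_f$ modulo $q$. There are $\asymp_k Q^3$ newforms of level at most $Q$. Let $\F_q$ be the set of newforms of level $q$ for which $\chi_f$ is primitive, and let
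\[
\omega_f\ =\ \frac{\Gamma(k-1)}{(4\pi)^{k-1}}\Big(\int_{\Gamma_0(q)\backslash\mathbb H}|f(x+iy)|^2y^{k-2}\,dx\,dy\Big)^{-1}
\]
be the harmonic weight.

\begin{theorem}\label{thm:main}
Let $\Pi$ be a unitary cuspidal automorphic representation of $\GL(4,\A_\Q)$ and let $k\ge2$. Then for all sufficiently large $Q$,
\[
\#\{\text{newforms $f$ of weight $k$ and level at most $Q$}:\ L(\half,\Pi\times f)\neq0\}\ \gg_{\Pi,k}\ Q^3.
\]
\end{theorem}

The same method bounds the second moment by its conjectured order of magnitude.

\begin{theorem}\label{thm:moment}
Let $\Pi$ and $k$ be as above, and let $N$ be the conductor of $\Pi$. Then for $Q\ge2$,
\[
\sum_{\substack{q\le Q\\(q,N)=1}}\frac1q\sum_{f\in\F_q}\omega_f\,|L(\half,\Pi\times f)|^2\ \ll_{\Pi,k}\ Q\log Q.
\]
\end{theorem}

\begin{remark}
The representation $\Pi$ may be ramified, and it need not be self-dual, cohomological, or tempered. Replacing $\Pi$ by $\Pi\otimes|\det|^{it}$ gives both theorems at any fixed point of the critical line.
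\end{remark}

\begin{remark}
The averages over the level and over the nebentypus are both essential to the argument. In particular we do not obtain a positive proportion among the self-dual forms $f$, nor among the level one Maass forms of \cite{BLM}.
\end{remark}

\section{Dirichlet polynomials as Fourier coefficients}\label{sec:setup}

Let $N$ be the conductor of $\Pi$, write $L(s,\Pi_p)=\prod_{i=1}^4(1-\alpha_i(p)p^{-s})^{-1}$, and put
\[
a_p=\sum_i\alpha_i(p),\qquad \rho_p=p^{-1/2}\max_i|\alpha_i(p)|.
\]
We have $\rho_p\le p^{-1/17}$ by \cite[Appendix]{RS}. Let $A(n,m)$ be the multiplicative function whose value at $(p^a,p^b)$ is the Schur polynomial $s_{(a+b,b,0,0)}$ in the $\alpha_i(p)$. Rankin--Selberg theory, for which we refer throughout to \cite{Cog}, gives the first two of the estimates
\begin{equation}\label{eq:RS}
\sum_{nm^2\le x}|A(n,m)|^2\ll x^{1+\varepsilon},\qquad
\sum_{p\le x}\frac{|a_p|^2\log p}{p}\ll\log x,\qquad
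\sum_p\rho_p^3<\infty .
\end{equation}
For the third, let $b_p=\sum_{i<j}\alpha_i(p)\alpha_j(p)$. When $p\nmid N$ the elementary symmetric functions of the $\alpha_i(p)$ have absolute values $|a_p|,|b_p|,|a_p|,1$. Hence $\rho_p^3\ll(1+|a_p|^2+|b_p|)p^{-18/17}$, and $\sum|b_p|p^{-\sigma}$ converges for $\sigma>1$ by Kim's exterior square lift \cite{Kim}. If $f$ is a newform of level prime to $N$, Cauchy's identity gives
\begin{equation}\label{eq:series}
L(s,\Pi\times f)=\sum_{n,m\ge1}\frac{A(n,m)\lambda_f(n)\chi_f(m)}{(nm^2)^s}\qquad(\Re s>1).
\end{equation}

It is convenient to separate such sums from the form $f$. On the compact group $\prod_p\mathrm U(2)$, with its Haar probability measure, consider the functions
\[
[n,m]=\prod_p\tr\big(\mathrm{Sym}^{v_p(n)}U_p\big)\,(\det U_p)^{v_p(m)}\qquad(n\in\N,\ m\in\Q_{>0}).
\]
They are orthonormal and satisfy
\begin{equation}\label{eq:ring}
[1,d][n,m]=[n,dm],\qquad [p,1][n,m]=[np,m]+[n/p,pm],\qquad\overline{[n,m]}=[n,1/(nm)],
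\end{equation}
where $[n/p,pm]=0$ if $p\nmid n$. Let $\T$ be the ring of finite sums $c=\sum c(n,m)[n,m]$, so that $\|c\|^2=\sum|c(n,m)|^2$. The \emph{length} of $c$ is the largest $nm^2$ occurring in it, and $c$ is \emph{integral} if only integers $m$ occur. The \emph{height} of $[n,m]$ is $nm_1m_2$, where $m=m_1/m_2$ in lowest terms. Let $\T_q$ be the subring in which the denominators of the $m$ are prime to $q$. For $f\in\F_q$ the Hecke relations show that
\[
c\ \longmapsto\ c_f:=\sum c(n,m)\lambda_f(n)\chi_f(m)
\]
is a ring homomorphism on $\T_q$. It commutes with complex conjugation on the span of the $[n,m]$ of height prime to $q$.

Fix a smooth $V\ge0$ supported in $[\frac12,2]$ with $V(1/x)=V(x)$ and $\widetilde V(0)=1$, where $\widetilde V(s)=\int V(x)x^{s-1}dx$. Our Dirichlet polynomials will be built from
\begin{equation}\label{eq:DX}
D_X=\sum_{n,m\ge1}\frac{A(n,m)}{\sqrt{nm^2}}\,V\Big(\frac{nm^2}X\Big)[n,m].
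\end{equation}
This vanishes for $X\le\frac12$, and $\|D_X\|\ll X^\varepsilon$ by \eqref{eq:RS}.

Next we attach a function on affine lattices to each $c\in\T$. Let $G=\SL(2,\R)$ and $\Gamma=\SL(2,\Z)$. We write $g\in G$ as
\[
g=\mathsf n(t)\mathsf a(y)\mathsf r(\vartheta)=
\begin{pmatrix}1&t\\&1\end{pmatrix}
\begin{pmatrix}y^{1/2}&\\&y^{-1/2}\end{pmatrix}
\begin{pmatrix}\cos\vartheta&\sin\vartheta\\-\sin\vartheta&\cos\vartheta\end{pmatrix},
\qquad dg=\frac{dt\,dy\,d\vartheta}{2\pi y^2}.
\]
Fix a nonzero $w\in C_c^\infty((1,2))$ with $w\ge0$, and put $W_0(g)=e(t)w(y)e^{ik\vartheta}$. Every nonzero row vector $v\in\Q^2$ has the form $m(0,1)\gamma$ with unique $m\in\Q_{>0}$ and $\gamma\in\mathsf n(\Z)\backslash\Gamma$. Define
\begin{equation}\label{eq:Theta}
F_c(g,v)=\sum_n\frac{c(n,m)}{\sqrt n}\,W_0(\mathsf a(n)\gamma g),\qquad
\Theta_c(g,x)=\sum_{v}F_c(g,v)\,e(vx),
\end{equation}
where $F_c(g,0)=0$ and $x=(\alpha,\theta)^{\mathsf T}\in\R^2$. Then $F_c(\gamma g,v)=F_c(g,v\gamma)$ for $\gamma\in\Gamma$. Since the $y$-coordinate of $g$ is $|(0,1)g|^{-2}$, we also have
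\begin{equation}\label{eq:support}
F_c(g,v)\ne0\quad\Longrightarrow\quad|vg|^2\le\text{length of }c.
\end{equation}

\begin{lemma}\label{lem:hecke}
For $\ell,m\in\N$ and $c\in\T$ we have
\[
\Theta_{[\ell,m]c}(g,x)=\ell^{-1/2}\sum_\sigma\Theta_c(\ell^{-1/2}\sigma g,\ m\sigma x),
\]
where $\sigma$ runs over the matrices $\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$ with $ad=\ell$ and $0\le b<d$.
\end{lemma}

\begin{proof}
The case $\ell=1$ is clear. Both sides obey Hecke's recursion in $\ell$, so it suffices to treat $[p,1]$. Let $C$ be the right $\Gamma$-invariant function on $\GL^+(2,\Q)$ with $C(\mathsf n(t)\gamma)=e(-t)C(\gamma)$ for $t\in\Q$, whose value at $\diag(nm,m)$ is $c(n,m)n^{-1/2}$ for $n\in\N$ and zero for $n\notin\N$. Then
\[
\Theta_c(g,x)=\sum_{\gamma\in\mathsf n(\Q)\backslash\GL^+(2,\Q)}C(\gamma)\,W_0\big((\det\gamma)^{-1/2}\gamma g\big)\,e((0,1)\gamma x).
\]
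The right side of the lemma is obtained by replacing $C(\gamma)$ with $p^{-1/2}\sum_\sigma C(\gamma\sigma^{-1})$. At $\diag(nm,m)$ this equals $n^{-1/2}\big(c(n/p,m)+c(np,m/p)\big)$ for $n\in\N$, and zero otherwise, in agreement with \eqref{eq:ring}.
\end{proof}

Let $E_{ij}$ be the $4\times4$ elementary matrices and put $u_{ij}(x)=I+xE_{ij}$. Let $\psi_0$ be the character of $\Q\backslash\A$ that equals $e(x)$ on $\R$ and is trivial on $\widehat\Z$. For a cusp form $\phi$ on $\GL(4,\A)$ put
\[
\mathcal P\phi(g)=\int_{(\Q\backslash\A)^3}\phi\big(u_{14}(x_1)u_{34}(x_3)u_{24}(x_2)g\big)\,\psi_0(-x_3)\,dx_1\,dx_2\,dx_3 .
\]
Real matrices are regarded as adelic matrices with trivial finite part.

\begin{lemma}\label{lem:period}
There is a smooth vector $\phi\in\Pi$, right invariant under the matrices in $\GL(4,\widehat\Z)$ with last row $(0,0,0,1)$, such that for all $X>0$, $g\in G$, and $x=(\alpha,\theta)^{\mathsf T}$,
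\[
\Theta_{D_X}(g,x)=X^{1/2}\,\mathcal P\phi\big(u_{13}(\alpha)u_{23}(\theta)\diag(X^{-1/2}g,I_2)\big).
\]
\end{lemma}

\begin{proof}
We specify the Whittaker function $W=W_\infty W_{\rm fin}$ of $\phi$. Take $W_{\rm fin}$ to be the normalized newvector, which has the stated invariance. By Shintani's formula, and by \cite{Miy} at the ramified primes, its value at $\diag(nm,m,1,1)$ for $n,m\in\Q_{>0}$ is $A(n,m)n^{-3/2}m^{-2}$ if $n,m\in\N$ and zero otherwise.

The Kirillov model of $\Pi_\infty$ contains every smooth Whittaker function on $\GL(3,\R)$ that is compactly supported modulo the unipotent subgroup \cite[Proposition 5]{Ja}. We may therefore choose $W_\infty$ so that, for $h\in\GL(2,\R)$,
\[
W_\infty(\diag(h,I_2))=(\det h)^{1/2}\,V(\det h)\,W_0\big((\det h)^{-1/2}h\big)
\]
if $\det h>0$, and $W_\infty(\diag(h,I_2))=0$ if $\det h<0$. The lemma now follows on inserting these values into the Fourier expansion
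$\mathcal P\phi(g')=\sum_{\gamma\in\mathsf n(\Q)\backslash\GL(2,\Q)}W(\diag(\gamma,I_2)g')$ from \cite[Lecture 5]{Cog}.
\end{proof}

\section{The large sieve inequality}\label{sec:sieve}

For $f$ of level about $Q$, the approximate functional equation of $L(\frac12,\Pi\times f)$ has length $Q^2$. The next theorem allows us to exceed this length by a small power of $Q$.

\begin{theorem}\label{thm:sieve}
Let $\Pi_1,\dots,\Pi_J$ be unitary cuspidal representations of $\GL(4,\A_\Q)$, and let $D_{j,X}$ be the polynomial \eqref{eq:DX} for $\Pi_j$. Let $2\le B\le Q$, and for $q\in\N$ put
\[
c_q=\sum_{j=1}^J\sum_T\kappa_{j,T}(q)\,T\int_{1/2}^{BQ^2}D_{j,X}\,\nu(X)\frac{dX}X .
\]
Here $T$ runs over the $[n,m]$ of height at most $B$, and $|\nu|\le2$. Each $\kappa_{j,T}$ is bounded by $B$, is periodic with period at most $B$, and vanishes unless $q$ is prime to the height of $T$. Then
\[
\sum_qw\Big(\frac qQ\Big)\frac1q\sum_{f\in\F_q}\omega_f|(c_q)_f|^2\ \le\ C_k\sum_qw\Big(\frac qQ\Big)\|c_q\|^2+O\big(B^{C}Q^{2/3}\big).
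\]
The exponent $C$ is absolute, $C_k$ depends only on $k$ and $w$, and the implied constant depends only on $k$, $w$, $V$, and the $\Pi_j$.
\end{theorem}

The automorphy of the $\Pi_j$ enters through the following lemma.

\begin{lemma}\label{lem:key}
Let $X\ge\frac12$, $g=\mathsf n(t)\mathsf a(y)\mathsf r(\vartheta)$, and $x=(\alpha,\theta)^{\mathsf T}$. Suppose that $\theta=b/d+\beta$ with $b\in\Z$ and $d\in\N$, and put $R=d(1+|\beta|\sqrt{Xy})$. Then, uniformly in $\alpha$,
\[
\Theta_{D_X}(g,x)\ \ll\ \min\Big(\frac{R^2}{\sqrt y}\Big(1+\frac Ry\Big),\ \frac{X^{3/2}}{y^2}\Big).
\]
\end{lemma}

\begin{proof}
We may take $\vartheta=0$. Put $z_1=\sqrt{y/X}$, $z_2=1/\sqrt{Xy}$, and $z=\diag(z_1,z_2,1,1)$. By Lemma~\ref{lem:period},
\[
\Theta_{D_X}(g,x)=X^{1/2}\,\mathcal P\phi\big(u_{13}(\alpha)u_{23}(\theta)u_{12}(t)z\big).
\]
Here $\mathcal P\phi$ is an average of values $\phi(g')$, where $g'$ is real and upper triangular with diagonal $z$. The lattice $g'^{-1}\Z^4$, rescaled to have covolume one, contains a vector of length $z_1^{-1}(z_1z_2)^{1/4}=(X/y^2)^{1/4}$. As $\phi$ is bounded and rapidly decreasing, $\phi(g')\ll X/y^2$. This proves the second bound.

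For the first, let $\phi'$ be the right translate of $\phi$ by the adelic matrix with real component $u_{23}(\beta/z_2)$ and finite component $u_{23}(-b/d)$. The function $\mathcal P\phi$ is left invariant under $u_{23}(\Q)$, so
\[
\Theta_{D_X}(g,x)=X^{1/2}\,\mathcal P\phi'(g_0),\qquad g_0=u_{12}(t)u_{13}(\alpha')z,\qquad\alpha'=\alpha-t\beta .
\]
We have
\[
\Ad(u_{23}(-s))E_{12}=E_{12}+sE_{13},\qquad \Ad(u_{23}(-s))E_{32}=E_{32}+s(E_{33}-E_{22})-s^2E_{23}.
\]
It follows that $\phi'$ is right invariant under $u_{12}(d\widehat\Z)$ and $u_{32}(d^2\widehat\Z)$, as well as under $u_{24}(\widehat\Z)$. Since all derivatives of $\phi$ are bounded, it also follows that
\begin{equation}\label{eq:deriv}
\sup|E_{12}^{i_1}E_{32}^{i_2}\phi'|\ll\rho^{\,i_1+2i_2}\qquad(0\le i_1,i_2\le2),\qquad\text{where }\rho=1+|\beta|/z_2=R/d .
\end{equation}

The root groups $u_{12},u_{14},u_{32},u_{34}$ generate an abelian group $S$. For $h,j\in\Q$ let $\phi'_{h,j}$ be the Fourier coefficient of $\phi'$ along $S(\Q)\backslash S(\A)$ for the character $\psi_0(hx_{12}+jx_{32}+x_{34})$. Expanding $\phi'$ along $S$ and integrating over $x_1$ and $x_3$ in the definition of $\mathcal P$, we get
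\begin{equation}\label{eq:exchange}
\mathcal P\phi'(g_0)=\int_0^1\sum_{h\in d^{-1}\Z}\ \sum_{j\in d^{-2}\Z}\phi'_{h,j}(g_s)\,ds,\qquad g_s=u_{24}(s)g_0 .
\end{equation}
The ranges of $h$, $j$, and $s$ come from the three invariance properties of $\phi'$. A matrix computation gives
\[
\Ad(g_s)E_{12}=y(E_{12}-sE_{14}),\qquad
\Ad(g_s)E_{32}=z_2^{-1}\big(E_{32}-sE_{34}+\alpha'(E_{12}-sE_{14})\big).
\]
Hence, at the point $g_s$, right differentiation by $E_{12}$ and by $E_{32}$ multiplies the $(h,j)$-th coefficient by $2\pi iyh$ and by $2\pi i(j-s+\alpha'h)/z_2$, respectively. A Fourier coefficient is at most the supremum of the function, so \eqref{eq:deriv} yields
\[
\phi'_{h,j}(g_s)\ll\Big(1+\frac{y|h|}\rho\Big)^{-2}\Big(1+\frac{|j-s+\alpha'h|}{z_2\rho^2}\Big)^{-2}.
\]
As $j$ and $s$ vary in \eqref{eq:exchange}, $j-s$ covers the real line $d^2$ times. So the second factor contributes $O(d^2z_2\rho^2)$, after which the sum over $h$ contributes $O(1+d\rho/y)$. Thus $\mathcal P\phi'(g_0)\ll z_2R^2(1+R/y)$, and $X^{1/2}z_2=y^{-1/2}$.
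\end{proof}

\begin{remark}
When $\theta=0$, the Fourier coefficients of $\Theta_{D_X}$ in $t$ and $\alpha$ are smoothly weighted sums of $A(n,m)S(h,n;c/m)$ over $n$ and $m\mid c$, with $S$ the Kloosterman sum. These have the shape of one side of the balanced formula for $\GL(4)$. The lemma bounds their generating series in $c$ uniformly in $\alpha$, as Wilton's estimate does for the coefficients of a cusp form on $\GL(2)$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:sieve}]
For integral $c,c'$ define
\[
\mathcal B_q(c,c')=\int_{\Gamma\backslash G}\ \sum_{\substack{v,v'\in\Z^2\\ v\equiv v'\ (\mathrm{mod}\ q)}}F_c(g,v)\overline{F_{c'}(g,v')}\,dg .
\]
The sum is locally finite and has compact support in $\Gamma\backslash G$. The value does not change if $c$ and $c'$ are both multiplied by $[1,d]$ with $d\in\N$ prime to $q$. By clearing denominators we therefore obtain a Hermitian form $\mathcal B_q$ on $\T_q$.

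We first show that
\begin{equation}\label{eq:bessel}
\frac1q\sum_{f\in\F_q}\omega_f|c_f|^2\le C_k\,\mathcal B_q(c,c)\qquad(c\in\T_q).
\end{equation}
We may assume $c$ is integral. Put $\Phi(g)=\sum_{v\equiv(0,1)\ (\mathrm{mod}\ q)}F_c(g,v)$. The stabilizer in $\Gamma$ of the class $(0,1)$ is $\Gamma_1(q)$. Hence $\Phi$ is $\Gamma_1(q)$-invariant, and its translates by $\Gamma_1(q)\backslash\Gamma$ are the sums over distinct classes modulo $q$. This gives $\int_{\Gamma_1(q)\backslash G}|\Phi|^2\le\mathcal B_q(c,c)$.

The lifts $\widetilde f(g)=y^{k/2}e^{ik\vartheta}f(t+iy)$ of the $f\in\F_q$ are orthogonal in $L^2(\Gamma_1(q)\backslash G)$, with $\|\widetilde f\|^2\ll_k q/\omega_f$. If $m(0,1)\gamma\equiv(0,1)$ modulo $q$, then $\gamma\in\Gamma_0(q)$ and $\widetilde f(g)=\chi_f(m)\widetilde f(\gamma g)$. Unfolding therefore gives
\[
\langle\Phi,\widetilde f\rangle=\sum_{n,m}c(n,m)\overline{\lambda_f(n)\chi_f(m)}\ \int_0^\infty w(y)y^{k/2}e^{-2\pi y}\frac{dy}{y^2}.
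\]
The integral is positive, and conjugating the Fourier coefficients permutes $\F_q$ and preserves $\omega_f$. So \eqref{eq:bessel} follows from Bessel's inequality.

Write $\lesssim$ for $\ll$ up to a factor $B^{O(1)}$ with an absolute exponent. By \eqref{eq:bessel} and sesquilinearity, it suffices to prove that
\begin{equation}\label{eq:offdiag}
\mathcal O:=\sum_q\kappa(q)w\Big(\frac qQ\Big)\big(\mathcal B_q(c,c')-\langle c,c'\rangle\big)\ \lesssim\ Q^{3/5}.
\end{equation}
Here $\kappa\lesssim1$ has period $P\le B^2$, and after clearing denominators
\[
c=[\ell,m]D_{j,X},\qquad c'=[\ell',m']D_{j',X'},
\]
with positive integers $\ell,m,\ell',m'\lesssim1$ and $X,X'\le BQ^2$. Both $c$ and $c'$ have length $\lesssim Q^2$.

The terms $v=v'$ in $\mathcal B_q(c,c')$ unfold to $\langle c,c'\rangle\int w(y)^2y^{-2}dy$. Rescaling $w$, we assume that the last integral equals $1$, as is implicit in \eqref{eq:offdiag}. In the remaining terms $v-v'=qd\,(0,1)\gamma$ for unique $d\in\N$ and $\gamma\in\mathsf n(\Z)\backslash\Gamma$. They unfold to
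\[
\int_{\mathsf n(\Z)\backslash G}\ \sum_{d\ge1}\sum_{v}F_c\big(g,v+(0,qd)\big)\overline{F_{c'}(g,v)}\,dg .
\]
Since $|(0,qd)g|=qd/\sqrt y$ and $q\geq Q$, \eqref{eq:support} lets us restrict to a range $d\lesssim\sqrt y$ that is independent of $q$. In particular $y^{-1}\lesssim1$. By Parseval's identity,
\begin{equation}\label{eq:parseval}
\mathcal O=\int_{\mathsf n(\Z)\backslash G}\ \sum_{d\lesssim\sqrt y}\ \int_0^1\!\!\int_0^1\Theta_c(g,x)\overline{\Theta_{c'}(g,x)}\,K(d\theta)\,d\alpha\,d\theta\,dg,
\end{equation}
where $K(\theta)=\sum_q\kappa(q)w(q/Q)e(-q\theta)$. Poisson summation gives
\[
K(d\theta)\lesssim Q\sum_{b\in\Z}(1+Qd|\beta_b|)^{-8},\qquad\beta_b=\theta-\frac b{Pd}.
\]

Fix $b$. By Lemma~\ref{lem:hecke}, $\Theta_c(g,x)$ is a sum of $\lesssim1$ values of $\Theta_{D_{j,X}}$. In each of them $y$ is multiplied by a factor between $\ell^{-1}$ and $\ell$, and $\theta$ by a positive integer $\lesssim1$. Lemma~\ref{lem:key} applies to each with denominator $Pd$ and
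\[
R\lesssim d+d|\beta_b|Q\sqrt y\lesssim\sqrt y\,(1+Qd|\beta_b|).
\]
Therefore $\Theta_c(g,x)\lesssim\min(\sqrt y,\,Q^3y^{-2})(1+Qd|\beta_b|)^3$, and the same holds for $\Theta_{c'}$. Finally
\[
\int_0^1Q\sum_{b\in\Z}(1+Qd|\beta_b|)^{-2}\,d\theta=2P,
\]
so \eqref{eq:parseval} gives
\[
\mathcal O\lesssim\int_0^\infty\sqrt y\,\min(y,\,Q^6y^{-4})\,\frac{dy}{y^2}\ll Q^{3/5}.
\]
This is \eqref{eq:offdiag}. The integrals over $X$ and $X'$ cost a further factor $(\log Q)^2$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Besides Theorem~\ref{thm:sieve} we need three lemmas: a first moment, a way to remove the harmonic weights, and an estimate for the mollifier.

The first two use Petersson's formula \cite[Chapter 14]{IK}. If $\chi$ is primitive modulo $q$ and $\chi(-1)=(-1)^k$, then
\begin{equation}\label{eq:petersson}
\sum_{\substack{f\in\F_q\\\chi_f=\chi}}\omega_f\overline{\lambda_f(n')}\lambda_f(n)
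=\mathbf 1_{n=n'}+2\pi i^{-k}\sum_{q\mid h}\frac1hJ_{k-1}\Big(\frac{4\pi\sqrt{nn'}}h\Big)\sums_{d\ (\mathrm{mod}\ h)}\overline\chi(d)\,e\Big(\frac{n'\bar d+nd}h\Big).
\end{equation}
The sum over $d$ is at most $\tau(h)(n,n',h)^{1/2}(hq)^{1/2}$ by \cite[Theorem 9.2]{KL}, and $J_{k-1}(x)\ll x$. Hence
\begin{equation}\label{eq:weil}
\text{the sum over $h$ in \eqref{eq:petersson} is }\ O\big((nn')^{3/4}q^{-1+\varepsilon}\big).
\end{equation}
Put $\delta_q(x)=q^{-1}\sum_\chi\chi(x)$, where $\chi$ runs over the primitive characters modulo $q$ with $\chi(-1)=(-1)^k$.

\begin{lemma}\label{lem:first}
Let $2\le B\le Q$, and let $c\in\T$ be integral of length at most $BQ^2$. Then
\[
\sum_{Q\le q\le2Q}\Big|\frac1q\sum_{f\in\F_q}\omega_fc_f-\delta_q(1)c(1,1)\Big|\ \ll\ BQ^{2/3}\|c\| .
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:petersson} with $n'=1$. The diagonal contributes $\sum_mc(1,m)\delta_q(m)$. Since $q|\delta_q(m)|\le(m-1,q)+(m+1,q)$, the terms with $2\le m\le B^{1/2}Q$ contribute $O(BQ^{1/2+\varepsilon}\|c\|)$ after summing over $q$.

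The terms with $h>Q^{100}$ are negligible by the bound from \cite{KL}. Fix $m$ and a dyadic range $H\le h<2H$ with $Q\le H\le Q^{100}$. Put $Y=BQ^2/m^2$ and $\|c\|_m^2=\sum_n|c(n,m)|^2$. We write the Bessel function as $\frac{4\pi}{h}\int_0^{\sqrt n}J_{k-1}'(4\pi u/h)\,du$ and use $|J_{k-1}'|\le1$. The range then contributes
\[
\ll\frac1{H^2}\int_0^{\sqrt Y}\sum_{Q\le q\le 2Q}\ \sum_{\substack{H\le h<2H\\ q\mid h}}\ \sums_{d\ (\mathrm{mod}\ h)}|\delta_q(m\bar d)|\,\Big|\sum_{u^2\le n\le Y}c(n,m)e\Big(\frac{nd}h\Big)\Big|\,du .
\]
By orthogonality $\sum_{x\ (\mathrm{mod}\ q)}|\delta_q(x)|^2\le1$, so the sum of $|\delta_q(m\bar d)|^2$ over $q,h,d$ is $O(H^2/Q)$. Each $h$ occurs for at most $\tau(h)$ values of $q$. By Cauchy--Schwarz and the additive large sieve \cite[Chapter 7]{IK}, the last display is
\[
\ll\frac{\sqrt Y}{H^2}\cdot\frac H{\sqrt Q}\cdot Q^\varepsilon(H+\sqrt Y)\|c\|_m\ \ll\ BQ^{1/2+\varepsilon}\,\frac{\|c\|_m}m .
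\]
Summing over $H$ and $m$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:weights}
For every $\epsilon>0$ there is a $K$ such that, for all large $q$,
\[
\frac1q\sum_{f\in\F_q,\ q\omega_f>K}\omega_f\ \le\ \epsilon .
\]
\end{lemma}

\begin{proof}
For $f\in\F_q$ and every prime $p$ we have $|\lambda_f(p)|\le2$ and $|\lambda_f(p)|^2-1=\overline{\chi_f}(p)\lambda_f(p^2)$. (When $p\mid q$ both sides vanish, because $\chi_f$ is primitive.) Let $S_1$ and $S_2$ be the sums of $(|\lambda_f(p)|^2-1)/p$ over $p\le q^{1/10}$ and over $q^{1/10}<p\le q^{1/5}$. By \eqref{eq:weil}, their mean squares for the measure $\omega_f/q$ are $O(1)$ and $o(1)$. So, outside a set of measure $\epsilon$, we have $|S_1|\ll_\epsilon1$ and $|S_2|\le\frac1{10}$. Let $f$ lie outside that set.

Give each squarefree $n$ composed of primes $p\le q^{1/10}$ the mass $|\lambda_f(n)|^2/n$. The total mass is $\prod(1+|\lambda_f(p)|^2/p)\gg_\epsilon\log q$. The mean of $\log n$ is at most $\sum4(\log p)/p\le\frac12\log q$, so at least half of the mass lies on $n\le q$. Multiply these $n$ by products of eleven distinct primes from $(q^{1/10},q^{1/5}]$, a range in which $\sum|\lambda_f(p)|^2/p\ge\frac12$. This gives
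\begin{equation}\label{eq:lower}
\sum_{q<n\le q^4}\frac{|\lambda_f(n)|^2}n\gg_\epsilon\log q .
\end{equation}
On the other hand, for $x\ge q$ the strip $0\le\Re z<1$, $\operatorname{Im}z>1/x$ meets each $\Gamma_0(q)$-orbit in $O(x/q)$ points \cite[Lemma 2.10]{Iw}. Integrating $|f|^2y^{k-2}$ over it gives $\sum_{n\le x}|\lambda_f(n)|^2\ll x/(q\omega_f)$. So the left side of \eqref{eq:lower} is $\ll(\log q)/(q\omega_f)$, and $q\omega_f\ll_\epsilon1$.
\end{proof}

We now define the mollifier. Fix $0<\eta<1/100$ with $9C\eta<1$, where $C$ is the exponent in Theorem~\ref{thm:sieve}. Fix smooth functions $P_0,P_1:\R\to[0,1]$ as follows: $P_0$ is even, is supported in $[-\eta,\eta]$, and has $P_0(0)=1$; $P_1$ is supported in $[-2,2+3\eta]$ and equals $1$ on $[-1,2+2\eta]$.

Let $r\ge5$ be a prime not dividing $N$, and let $\psi$ run over the $J=(r-3)/2$ even primitive characters modulo $r$. We shall average over $\psi$ in order to dispose of the root number, somewhat as Luo \cite{Luo} averages over a small factor of the modulus. The twist $\Pi_\psi=\Pi\otimes\psi$ has conductor $Nr^4$ and local parameters $\psi(p)\alpha_i(p)$. Let $D_{\psi,X}$ be its polynomial \eqref{eq:DX}, and put
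\[
\mathbf L_{\psi,p}(s)=\prod_{i=1}^4\det\big(1-\psi(p)\alpha_i(p)p^{-s}U_p\big)^{-1},\qquad
\prod_p\mathbf L_{\psi,p}(s)^{-1}=\sum_{\ell\ge1}\frac{\mu_\psi(\ell)}{\ell^s}.
\]
Then $\mu_\psi(\ell)$ is a linear combination of the $[n,m]$ with $n,m\in\N$ and $nm^2=\ell$. Its supremum, and hence each of its coefficients, is at most $\tau_8(\ell)\sqrt\ell$. For $\xi\in\R$ define
\[
M_{\psi,q}=\sum_{(\ell,q)=1}\frac{\mu_\psi(\ell)}{\sqrt\ell}P_0\Big(\frac{\log\ell}{\log Q}\Big),\qquad
D_\psi(\xi)=\int_0^\infty D_{\psi,X}\,X^{-\frac{1+i\xi}{\log Q}}P_1\Big(\frac{\log X}{\log Q}\Big)\frac{dX}X .
\]

\begin{lemma}\label{lem:model}
Put $\mathfrak h(q)=\exp(5\sum_{p\mid q}|a_p|^2/p)$ and $\Delta_{\psi,\psi'}=\sum_{p\le Q^3}|a_p|^2|\psi(p)-\psi'(p)|^2/p$. Then for large $Q$,
\[
\big\langle D_\psi(\xi)\overline{M_{\psi,q}},\ D_{\psi'}(\xi)\overline{M_{\psi',q}}\big\rangle\ \ll\ (1+|\xi|)^{O(1)}\,\mathfrak h(q)\exp(-\Delta_{\psi,\psi'}),
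\]
with implied constants independent of $r$. If $\psi\neq\psi'$, then $\Delta_{\psi,\psi'}\to\infty$ as $Q\to\infty$.
\end{lemma}

\begin{proof}
We expand the cutoffs in Fourier integrals, as is done for sieve weights in \cite[Appendix D]{GT}. Write $P_0(x)=\int\widehat P_0(t)e^{-itx}dt$ and $e^{-x}P_1(x)=\int\widehat P_1(t)e^{-itx}dt$, with Schwartz functions $\widehat P_0,\widehat P_1$. Only primes $p\le Q^3$ occur in our polynomials, so
\begin{align}
D_\psi(\xi)&=\int_\R\widehat P_1(t-\xi)\,\widetilde V\Big(\frac{it}{\log Q}\Big)\prod_{p\le Q^3}\mathbf L_{\psi,p}\Big(\frac12+\frac{it}{\log Q}\Big)dt,\label{eq:Dint}\\
M_{\psi,q}&=\int_\R\widehat P_0(t)\prod_{p\le Q^3,\ p\nmid q}\mathbf L_{\psi,p}\Big(\frac12+\frac{it}{\log Q}\Big)^{-1}dt .\nonumber
\end{align}
Here $|\widetilde V|\le1$. The inner product is thus an integral over $t_1,\dots,t_4$ of a product of local means $I_p$. With $s_j=\frac12+it_j/\log Q$ these are
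\[
I_p=\int_{\mathrm U(2)}\frac{\mathbf L_{\psi,p}(s_1)\,\overline{\mathbf L_{\psi',p}(s_3)}}{\overline{\mathbf L_{\psi,p}(s_2)}\,\mathbf L_{\psi',p}(s_4)}\,dU_p,
\]
the denominator being omitted if $p\mid q$. The logarithm of the integrand is
\[
x_p\tr U_p+y_p\overline{\tr U_p}+x_p'\tr U_p^2+y_p'\overline{\tr U_p^2}+O(\rho_p^3),
\]
where $x_p,y_p\ll\rho_p$ and $x_p',y_p'\ll\rho_p^2$. The functions $\tr U_p$, $\tr U_p^2$, and $(\tr U_p)^2$ have mean $0$, and $|\tr U_p|^2$ has mean $1$. Hence
\begin{equation}\label{eq:local}
|I_p|=|1+x_py_p+O(\rho_p^3)|\le\exp\big(\Re x_py_p+O(\rho_p^3)\big).
\end{equation}

For $p\nmid q$ we have $x_p=a_p(\psi(p)p^{-s_1}-\psi'(p)p^{-s_4})$ and $\overline{y_p}=a_p(\psi'(p)p^{-s_3}-\psi(p)p^{-s_2})$. With $Z=2+\max|t_j|$ this gives
\[
\Re x_py_p=\frac{|a_p|^2}p\Big(-|\psi(p)-\psi'(p)|^2+O\Big(\min\Big(1,\frac{Z\log p}{\log Q}\Big)\Big)\Big).
\]
By \eqref{eq:RS}, the error terms contribute $O(1)$ from $p\le Q^{1/Z}$ and $O(1)$ from each range $x<p\le x^2$, so $O(\log Z)$ in all. For $p\mid q$ we have $|x_py_p|\le|a_p|^2/p\le(5-|\psi(p)-\psi'(p)|^2)|a_p|^2/p$. Since $\sum\rho_p^3$ converges, we conclude that
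$\prod|I_p|\ll Z^{O(1)}\mathfrak h(q)\exp(-\Delta_{\psi,\psi'})$. Integrating over the $t_j$ proves the bound.

For the last assertion, let $L^*$ denote an $L$-function with its factors at $p\mid Nr$ removed. For $\sigma>1$, the convergence of $\sum\rho_p^3$ gives
\[
\sum_p\frac{|a_p|^2|\psi(p)-\psi'(p)|^2}{p^\sigma}=2\log L^*(\sigma,\Pi\times\widetilde\Pi)-2\log|L^*(\sigma,\Pi_\psi\times\widetilde\Pi_{\psi'})|+O(1).
\]
The first $L$-function has a pole at $\sigma=1$. If $\psi\ne\psi'$ the second does not, since $\Pi\otimes\psi\overline{\psi'}$ is ramified at $r$ and so is not isomorphic to $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose $r$ at the end. All $o(1)$ terms refer to $Q\to\infty$ with $r$ fixed. Put $q_0=2rN$, and for a function $\Xi$ on newforms write
\[
\E[\Xi]=\frac1{\mathcal W}\sum_{q\equiv1\ (\mathrm{mod}\ q_0)}w\Big(\frac qQ\Big)\frac1q\sum_{f\in\F_q}\omega_f\,\Xi(f),
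\qquad \mathcal W=\sum_{q\equiv1\ (\mathrm{mod}\ q_0)}w\Big(\frac qQ\Big)\asymp\frac Q{q_0}.
\]
Write $\|\Xi\|_\E=\E[|\Xi|^2]^{1/2}$. By \eqref{eq:weil}, $\E[1]\le1+o(1)$.

We need two averages over $q\equiv1\ (\mathrm{mod}\ q_0)$, taken with the weights $w(q/Q)/\mathcal W$. For odd $q$ we have $\delta_q(1)\ge\frac12-\sum_{p\mid q}1/p-O(1/q)$. Since $\sum_{p\ge3}p^{-2}<\frac14$,
\begin{equation}\label{eq:meandelta}
\text{the average of $\delta_q(1)$ is at least $\tfrac14$ for large $Q$.}
\end{equation}
Next, $\mathfrak h(q)=\sum_{d\mid q}\mathfrak h_0(d)$, where $\mathfrak h_0\ge0$ is multiplicative, is supported on squarefree numbers, and has $\mathfrak h_0(p)\ll|a_p|^2/p$. Thus $\sum\mathfrak h_0(d)/d$ converges. The sum of $\mathfrak h(q)$ over our $q\le 2Q$ is at most $\sum_{d\le2Q}\mathfrak h_0(d)(2Q/(dq_0)+1)=O(Q/q_0)+o(Q)$. So
\begin{equation}\label{eq:meanh}
\text{the average of $\mathfrak h(q)$ is bounded independently of $r$ for large $Q$.}
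\end{equation}

\medskip\noindent\emph{The approximate functional equation.}
Let $f\in\F_q$ with $q\equiv1\ (\mathrm{mod}\ q_0)$ and $Q\le q\le2Q$. The function $\Lambda(s)=\mathfrak q^{s/2}\gamma(s)L(s,\Pi_\psi\times f)$ is entire and bounded in vertical strips, and $\Lambda(s)=\epsilon\,\overline{\Lambda(1-\bar s)}$ with $|\epsilon|=1$. Neither $\mathfrak q=N^2r^8q^4$ nor the gamma factor $\gamma(s)$ depends on $\psi$, and $\gamma(s)$ is holomorphic slightly to the left of $\Re s=\frac12$.

If $\sigma$ is an unramified representation of $\GL(n,\Q_p)$ with central character $\omega_\sigma$, and $\tau$ has conductor $p^a$, then $\epsilon(\frac12,\sigma\times\tau)=\omega_\sigma(p)^a\epsilon(\frac12,\tau)^n$. This applies at every finite place. The primes dividing $q$ involve $\psi$ only through $\psi(q)^4=1$, and the primes dividing $Nr$ involve $f$ only through $\chi_f(Nr^4)$. Therefore
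\begin{equation}\label{eq:root}
\epsilon\,\overline{\gamma(\half)}\big/\gamma(\half)=\epsilon_\psi\,\epsilon_f,
\end{equation}
where both factors have modulus one, $\epsilon_\psi$ is independent of $f$, and $\epsilon_f$ is independent of $\psi$.

Put
\[
H_q(s)=\mathfrak q^{s/2}\,\frac{\gamma(\frac12+s)}{\gamma(\frac12)}\,\frac{\int P_0(x)Q^{xs}dx}{\int P_0(x)dx},\qquad
\nu_q(X)=\frac1{2\pi i}\int_{(2)}H_q(s)X^{-s}\frac{ds}s .
\]
The usual contour shift gives $L(\frac12,\Pi_\psi\times f)=I+\epsilon_\psi\epsilon_f\bar I$, where by \eqref{eq:series}
\[
I=\frac1{2\pi i}\int_{(2)}L(\half+s,\Pi_\psi\times f)\widetilde V(s)H_q(s)\frac{ds}s=\int_0^\infty(D_{\psi,X})_f\,\nu_q(X)\frac{dX}X .
\]
Moving the contour in $\nu_q$ to the right shows that $\nu_q(X)\ll_{A,r}(Q^{2+\eta}/X)^A$ for all $A>0$. Moving it slightly to the left shows that $\nu_q(X)=1+o(1)$ for $\frac12\le X\le2$. On the line $s=(1+i\xi)/\log Q$ we have
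\begin{equation}\label{eq:H}
H_q(s)\ll_A(1+|\xi|)^{-A},
\end{equation}
with a constant independent of $r$ once $Q$ is large. In particular $\nu_q(X)\ll1$ for $X\ge\frac12$. Since $(D_{\psi,X})_f\ll X$, the range $X\geq Q^{2+2\eta}$ is negligible, and
\begin{equation}\label{eq:afe}
L(\half,\Pi_\psi\times f)=(\mathbf D_{\psi,q})_f+\epsilon_\psi\epsilon_f\,\overline{(\mathbf D_{\psi,q})_f}+O_r(Q^{-10}),
\end{equation}
where
\begin{equation}\label{eq:boldD}
\mathbf D_{\psi,q}=\int_0^\infty D_{\psi,X}\,\nu_q(X)P_1\Big(\frac{\log X}{\log Q}\Big)\frac{dX}X
=\frac1{2\pi}\int_\R H_q\Big(\frac{1+i\xi}{\log Q}\Big)D_\psi(\xi)\frac{d\xi}{1+i\xi}.
\end{equation}
From now on $L_\psi$, $\mathbf D_\psi$, and $M_\psi$ denote $L(\frac12,\Pi_\psi\times f)$, $(\mathbf D_{\psi,q})_f$, and $(M_{\psi,q})_f$, viewed as functions of $f$. Note that $M_\psi\ll Q^{2\eta}$.

\medskip\noindent\emph{The first moment.}
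By the first expression in \eqref{eq:boldD}, $\mathbf D_{\psi,q}M_{\psi,q}$ is an integral over $X$ of a combination of $O(Q^\eta)$ elements $[n,m]D_{\psi,X}$, with coefficients $O(Q^\varepsilon)$. These elements do not depend on $q$. They are integral, of length at most $Q^{2+5\eta}$ and of norm $O(Q^\varepsilon)$. We apply Lemma~\ref{lem:first} to each, which gives a total error $O_r(Q^{2/3+7\eta})=o(\mathcal W)$. The coefficient of $[1,1]$ in $\mathbf D_{\psi,q}M_{\psi,q}$ is $\int V(1/X)\nu_q(X)\,dX/X=1+o(1)$. So by \eqref{eq:meandelta},
\begin{equation}\label{eq:m1}
\Re\,\E[\mathbf D_\psi M_\psi]\ge\tfrac14+o(1).
\end{equation}

\medskip\noindent\emph{The second moment.}
Let $z_\psi$ be complex numbers with $|z_\psi|\le1$. For each $\xi$, Theorem~\ref{thm:sieve} applies with $B=Q^{3\eta}$ to
\[
c_q=\mathbf 1_{q\equiv1\ (\mathrm{mod}\ q_0)}\sum_\psi z_\psi D_\psi(\xi)\overline{M_{\psi,q}} .
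\]
Indeed, if $nm^2=\ell\le Q^\eta$, then the height of $\overline{[n,m]}$ is $n^2m\le Q^{2\eta}$ and has the same prime factors as $\ell$, while the conditions on $q$ have period $q_0\ell$. By our choice of $\eta$, the error term is $o(\mathcal W)$ uniformly in $\xi$. By Lemma~\ref{lem:model} and \eqref{eq:meanh}, the average of $\|c_q\|^2$ is
\[
\ll(1+|\xi|)^{O(1)}\Big(\sum_\psi|z_\psi|^2+o(1)\Big).
\]
Now use the second expression in \eqref{eq:boldD}, in which $H_q$ does not depend on $\psi$. Minkowski's inequality and \eqref{eq:H} give
\begin{equation}\label{eq:m2}
\Big\|\sum_\psi z_\psi\mathbf D_\psi\overline{M_\psi}\Big\|_\E\le C_0\Big(\sum_\psi|z_\psi|^2\Big)^{1/2}+o(1),
\end{equation}
where $C_0$ depends on $\Pi$ and $k$ but not on $r$.

\medskip\noindent\emph{Conclusion.}
Choose $r$ so large that $C_0J^{-1/2}\le\frac1{10}$. By Cauchy--Schwarz and \eqref{eq:m2} with $z_\psi=\overline{\epsilon_\psi}/J$,
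\[
\Big|\E\Big[\epsilon_f\cdot\frac1J\sum_\psi\epsilon_\psi\overline{\mathbf D_\psi}M_\psi\Big]\Big|\le\frac1{10}+o(1).
\]
Together with \eqref{eq:afe} and \eqref{eq:m1}, this shows that for each large $Q$ there is a $\psi$ with $|\E[L_\psi M_\psi]|\ge\frac1{10}$. For this $\psi$, \eqref{eq:afe} and \eqref{eq:m2} also give $\|L_\psi M_\psi\|_\E\le2C_0+o(1)$. Hence
\[
\E[\mathbf 1_{L_\psi\ne0}]\ge\frac{|\E[L_\psi M_\psi]|^2}{\|L_\psi M_\psi\|_\E^2}\ge\frac1{500\,C_0^2}.
\]
By Lemma~\ref{lem:weights}, for a suitable fixed $K$ at least half of this mass is carried by forms with $q\omega_f\le K$. Each such form has mass $O(Kq_0Q^{-3})$, so there are $\gg_{\Pi,k}Q^3$ of them. Their twists $f\otimes\psi$ are distinct newforms of weight $k$ and level $qr^2\le2r^2Q$, and
\[
L(\half,\Pi\times(f\otimes\psi))=L(\half,\Pi_\psi\times f)\ne0 .
\]
Replacing $Q$ by $Q/(2r^2)$ completes the proof.
\end{proof}

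\begin{proof}[Proof of Theorem~\ref{thm:moment}]
For $\Pi$ itself and any $q\in[Q,2Q]$ prime to $N$, formulas \eqref{eq:H}--\eqref{eq:boldD} hold with $\mathfrak q=N^2q^4$ and with $\epsilon_\psi\epsilon_f$ replaced by a number of modulus one. Let $D(\xi)$ be the corresponding polynomial. By \eqref{eq:Dint}, and \eqref{eq:local} with all denominators omitted,
\[
\|D(\xi)\|^2\ll\exp\Big(\sum_{p\le Q^3}\frac{|a_p|^2}p\Big)\ll L\Big(1+\frac1{\log Q},\Pi\times\widetilde\Pi\Big)\ll\log Q,
\]
where the middle step uses \eqref{eq:RS}. Apply Theorem~\ref{thm:sieve} to $c_q=D(\xi)$ and integrate over $\xi$ as before. This bounds the sum in the theorem, weighted by $w(q/Q)$, by $O(Q\log Q)$. Summing over $Q$ in a geometric progression removes the weight.
\end{proof}

\end{document}
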